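\documentclass[11pt,oneside,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{THE}{Theorem}[section]
\newtheorem{LE}[THE]{Lemma}
\newtheorem{PR}[THE]{Proposition}
\newtheorem{COR}[THE]{Corollary}
\theoremstyle{definition}
\newtheorem{DEF}[THE]{Definition}
\newtheorem{eg}[THE]{Example}
\numberwithin{equation}{section}
\DeclareMathOperator{\Tait}{Tait}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\SFH}{SFH}
\newcommand{\F}{\mathbb F}
\newcommand{\HH}{\mathcal H}
\newcommand{\NN}{\mathcal N}
\newcommand{\sA}{\mathsf A}\newcommand{\sB}{\mathsf B}
\newcommand{\sC}{\mathsf C}\newcommand{\sD}{\mathsf D}
\newcommand{\sR}{\mathsf R}\newcommand{\sK}{\mathsf K}
\newcommand{\sZ}{\mathsf Z}

\title{$\mathfrak{sl}(3)$ Khovanov homology and the detection of planar webs}
\author{Claude}
\date{Autonomous unpublished manuscript}

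\begin{document}
\begin{abstract}
We prove that an oriented spatial web with planar underlying graph is isotopic into a plane if and only if its $\mathfrak{sl}(3)$ Khovanov homology over $\mathbb Z/2$ lies in one homological degree. The hypothesis on the underlying graph cannot be removed. For theta graphs, the dimension of the homology already detects planarity. The proof uses a spectral sequence from equivariant $\mathfrak{sl}(3)$ homology to a Heegaard Floer homology of the web.
\end{abstract}
\maketitle

\section{Introduction}
Khovanov's $\mathfrak{sl}(3)$ link homology \cite{Kh} is built from planar \emph{webs}. These are directed trivalent graphs, possibly with circle components, in which each vertex is a source or a sink. Xie \cite{X} extended the theory to a relatively bi-graded invariant $\HH(\Gamma)$ of webs $\Gamma\subset\mathbb R^3$, with one operator for each edge. Using the instanton homologies of Kronheimer and Mrowka \cite{KM}, he proved that the module $\HH(\Gamma;\F)$, where $\F=\mathbb Z/2$, detects the planar theta graph among spatial theta graphs.

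For links there are many related results. Khovanov homology detects unlinks \cite{HN,BS}, the links for which it has minimal rank are classified \cite{XZ}, and $\mathfrak{sl}(P)$ homology in characteristic $P$ detects split links \cite{Wa}. For webs with vertices, we know of no planarity detection theorem beyond Xie's.

We prove such a theorem for every planar web, and without using the module structure. A spatial web is \emph{planar} if it is isotopic into a plane, and \emph{abstractly planar} if its underlying graph has a planar embedding. Let $\Tait(\Gamma)$ be the number of \emph{Tait colorings}: colorings of the edges by $1,2,3$ with three different colors at each vertex.

\begin{THE}\label{main}
Let $\Gamma$ be an abstractly planar spatial web, not necessarily connected, and let $\Gamma_0$ be a planar embedding of the same web. The following are equivalent:
\begin{enumerate}[label=(\alph*)]
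\item $\Gamma$ is planar;
\item $\HH(\Gamma;\F)\cong\HH(\Gamma_0;\F)$ as relatively bi-graded vector spaces;
\item $\HH(\Gamma;\F)$ is supported in one homological degree;
\item $\dim\HH(\Gamma;\F)=\Tait(\Gamma)$, and any two disjoint cycles of $\Gamma$ have linking number zero.
\end{enumerate}
\end{THE}

Abstract planarity is needed for (c) to imply (a): Example \ref{nonplanar} is a web with a $K_{3,3}$ minor which satisfies (c). The Hopf link shows that the linking condition in (d) is needed. That condition is empty for theta graphs, so we also sharpen Xie's module criterion in its own setting.

\begin{COR}\label{theta}
Every spatial theta graph satisfies $\dim\HH(\Gamma;\F)\ge6$. Equality holds if and only if $\Gamma$ is planar.
\end{COR}

We use Heegaard Floer homology in place of instanton homology. Let $\Lambda=\F[E_1,E_2,E_3]$ be the ring of symmetric polynomials in $\Lambda'=\F[\xi_1,\xi_2,\xi_3]$, and let $\HH_\Lambda(\Gamma)$ be the equivariant $\mathfrak{sl}(3)$ homology of Mackaay and Vaz \cite{MV}. We define a $\Lambda$-module $\NN(\Gamma)$ by specializing the Floer complex of Alishahi and Eftekhary \cite{AE}.

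\begin{THE}\label{ss}
For every spatial web $\Gamma$ there is a spectral sequence, compatible with the edge operators, with second page $\HH_\Lambda(\Gamma)\otimes_\Lambda\Lambda'$ and converging to $\NN(\Gamma)\otimes_\Lambda\Lambda'$.
\end{THE}

Under condition (d) this makes $\NN(\Gamma)$ free. In Section \ref{short} we deduce that the sutured Floer homology of the exterior is as narrow as possible in the direction of a digon or square face. We also show that freeness passes to the webs obtained by removing that face. In Section \ref{detect} we find a disk bounded by the face and finish by induction.

Floer homology of bipartite spatial graphs is developed in \cite{AE,Bao,HO,BD}. Theorem \ref{ss} is modelled on Dowlin's spectral sequence for Khovanov homology \cite{D2} and his conjecture for $\mathfrak{sl}(n)$ link homology \cite{D1}. Our exact triangle extends the one of Ozsv\'ath and Szab\'o \cite{OS} by allowing a variable on the singular edge, and we use Koszul matrix factorizations as in \cite{KR}. The crossing circle argument in Section \ref{band} follows Scharlemann and Thompson \cite{ST}.

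All Khovanov and Floer homologies below have coefficients in $\F$. We make no claim about other characteristics.

\section{Equivariant $\mathfrak{sl}(3)$ Khovanov module for spatial webs}

\subsection{The module and its exact triangles}
Put
\[
q(X)=X^2+E_1X+E_2,\qquad p(X)=Xq(X)+E_3=\textstyle\prod_i(X+\xi_i).
\]
An edge $g$ joining two vertices can be \emph{unzipped}: it is replaced by two parallel strands, and its endpoints disappear. The results $\Gamma^{(j)}$, $j\in\mathbb Z$, differ by half twists. If $g$ has no crossings in a diagram, we index them so that $\Gamma^{(0)}$ has no new crossing and $\Gamma^{(\pm1)}$ has one, of sign $\pm$ in the convention of \cite{Kh,X}.

We recall the following from \cite{MV}. A plane web $\Gamma$ has a free graded $\Lambda$-module $F_\Lambda(\Gamma)$ of rank $\Tait(\Gamma)$, with commuting edge operators such that
\begin{equation}\label{rel}
p(X_e)=0,\qquad (X+X_a)(X+X_b)(X+X_c)=p(X)
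\end{equation}
whenever $a,b,c$ meet at a vertex. Adding a circle tensors the module with $\Lambda[X]/p(X)$. There are zip and unzip maps between $F_\Lambda(\Gamma^{(0)})$ and $F_\Lambda(\Gamma)$. Their composite on $F_\Lambda(\Gamma^{(0)})$ is the sum of the operators of the two strands. Khovanov's digon and square decompositions hold over $\Lambda$. In particular, if $\Gamma$ has a digon or square face, then $F_\Lambda(\Gamma)$ is spanned by the images of the zips along the edges of that face.

The cube of resolutions of a diagram $D$ is a complex $F_\Lambda(D)$, which computes $\HH(\Gamma;\F)$ on setting $E_i=0$. Its homology is $\HH_\Lambda(\Gamma)$. We need independence of the diagram only for links. Operators on the two sides of a crossing are homotopic, so each edge has one operator on homology. By construction, $T=\HH_\Lambda$ has exact triangles
\begin{equation}\label{tri}
T(\Gamma^{(j)})\to T(\Gamma)\to T(\Gamma^{(j+1)})\to T(\Gamma^{(j)})\qquad(j=-1,0).
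\end{equation}
Over the fraction field of $\Lambda'$, any module satisfying \eqref{rel} splits into summands indexed by Tait colorings $c$, on which $X_e=\xi_{c(e)}$.

\begin{LE}\label{edge}
Let $g$ be an edge of a plane web. Let $a,b$ and $c,d$ be the operators of the other edges at its two ends, labelled so that $\Gamma^{(0)}$ joins $a$ to $c$. Put $y=a+c$ and $z=a+d$. On $F_\Lambda(\Gamma)$ we have $\ker z=\operatorname{im}y$, and the kernel and cokernel of $y$ are free over $\Lambda$. The zip and unzip at $g$ have free cokernels.
\end{LE}
\begin{proof}
Remove circles, digons and squares outside a neighborhood of $g$. The outside reduces to two arcs or to a web with two vertices \cite{Ku}. So there are only two cases. In the first, $\Gamma$ is the theta graph, its module is $\F[a,b,X_g]$, and $y=0$, $z=a+b$. Here the zip is onto and the unzip is split injective. In the second, the module is $\F[a,b,X_g][c]/((c+a)(c+b))$, with $y=c+a$ and $z=c+b$. Here the zip is split injective and the unzip is onto.
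\end{proof}

Let $\mathfrak p\subset\Lambda'$ be a prime containing neither $\xi_1+\xi_3$ nor $\xi_2+\xi_3$. Then $T(\Gamma)\otimes\Lambda'_{\mathfrak p}=\bigoplus_M T(\Gamma)_M$, where $M$ is the set of edges on which $X_e=\xi_3$. This set meets each vertex once. Its complement $Z$ is a link, called a \emph{$2$-factor} of $\Gamma$.

\begin{LE}\label{local}
If $\Gamma$ is a plane web, then $T(\Gamma)_M\cong T(Z)_\emptyset$. The operator of an edge of $Z$ corresponds to $X$ or $X+\xi_1+\xi_2$, where $X$ is the operator of its component. This correspondence can be chosen to depend only on the abstract web and $M$.
\end{LE}
\begin{proof}
Unzip every second edge of each cycle of $Z$ that has vertices, so that edges of $M$ are joined to each other. In the relevant triangle \eqref{tri} the third term has no summand with these eigenvalues. So we obtain an isomorphism with the summand of $T(Z\cup Y)$ on which exactly the new link $Y$ has eigenvalue $\xi_3$.

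At a crossing of $Y$ with $Z$, the smoothing has no such summand. At a crossing of $Y$ with itself, the singular resolution has none. In either case \eqref{tri} allows us to change the crossing. We may therefore make $Y$ a split unlink and remove it by the circle formula.
\end{proof}

\subsection{The homological degree of a coloring}
Over the fraction field of $\Lambda'$, each Tait coloring $c$ of $\Gamma$ occurs in exactly one resolution of $D$, with dimension one. In that resolution a crossing is smoothed exactly when its strands have the same color. So $c$ contributes one dimension to homology, in degree
\begin{equation}\label{deg}
h(c)=\text{signed number of crossings whose strands have different colors}.
\end{equation}
The faces of a connected plane web can be $3$-colored. Giving each edge the color missing from its two sides gives a \emph{canonical coloring}, in which the boundary of every face uses only two colors.

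\begin{PR}\label{degree}
We have $\dim\HH(\Gamma;\F)\ge\Tait(\Gamma)$. If equality holds, then $\HH_\Lambda(\Gamma)$ is free. In Theorem \ref{main}, (c) implies (d).
\end{PR}
\begin{proof}
The minimal model of the graded complex $F_\Lambda(D)$ is free of rank $\dim\HH(\Gamma;\F)$, and its homology has rank $\Tait(\Gamma)$. Equality holds exactly when its differential vanishes. This happens under (c), and then $h$ is constant.

Write $h(c)=\mathrm{const}-\sum_i\langle M_i,M_i\rangle$, where $M_i$ is the chain of edges of color $i$ and $\langle\, ,\rangle$ is the symmetric bilinear form counting signed crossings. Let $f,f'$ be disjoint face cycles of components of $\Gamma_0$. In the canonical coloring we can exchange two colors along $f$, along $f'$, or along both. The second difference of $h$ over these four colorings is $\pm2$ or $\pm4$ times the linking number of $f$ and $f'$ in $\Gamma$. So this number vanishes. Given any two disjoint cycles, write each as the sum of the faces on its side away from the other. This proves (d).
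\end{proof}

\begin{eg}\label{nonplanar}
Put a square $v_1v_2v_3v_4$ on the equator of the unit sphere. In the vertical disk through $v_2,v_4$ put a small square, and join its vertices radially to $v_2$, $v_4$ and the two poles. Do the same for $v_1,v_3$, and move this last piece outside the sphere by inversion. The result is a web with twelve vertices. Contracting the second and third squares gives $K_{3,3}$ with one doubled edge.

These two squares bound disjoint disks, so they have no crossings in a suitable diagram. The square decomposition splits the complex into those of four webs. Each can be pushed onto the sphere, so each has homology in one degree. The coloring in which all six edges between squares have color $1$ induces a coloring of each of the four. By \eqref{deg} the four degrees agree. Thus (c) holds for a web which is not abstractly planar.
\end{eg}

\section{The module $\NN$ and the spectral sequence}

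\subsection{Grid complexes for bipartite graphs}
Consider an $n\times n$ toroidal grid with markings in its cells, at least one in each row and column. Several markings may share a cell. This defines a bipartite spatial graph $G$. Its sources are the rows and its sinks are the columns, drawn at two different heights. Each marking gives a vertical edge, which we call a \emph{segment}. The grid is a Heegaard diagram for the exterior of $G$, with one meridional suture on each segment.

Give each segment a variable $U_e$. Let $C$ be the free $\F[U_e]$-module on the grid states, and let $\partial$ count empty rectangles, weighted by the variables they contain. As in \cite{OSS},
\[
\partial^2=W:=\sum_v\rho_v,\qquad\rho_v=\prod_{e\ni v}U_e .
\]
We use three facts.
\begin{enumerate}[label=(G\arabic*)]
\item Let $\mathcal G$ be the abelian group generated by a symbol $\mu$ and the segments, with relations $\sum_{e\ni v}e=2\mu$. Maslov indices and multiplicities of domains define a relative $\mathcal G$-grading, with $\deg\partial=-\mu$ and $\deg U_e=-e$. Over $\mathcal A=\F[U_e]/(W)$, the graded homotopy type of $C$ is an invariant of the spatial graph, and can be computed from any admissible Heegaard diagram (\cite[Theorem 1.1]{AE}; see \cite[Section 3]{BD} for this form of the grading). Setting $U_e=1$ deletes $e$. Setting all variables to zero gives the sutured Floer homology $\SFH(G)$ of the exterior.
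\item A perfect matching $M$ of $G$ gives an absolute grading $\gr_M(x)=\mathcal J(x-M,x-M)+1$, with $\mathcal J$ the symmetric bilinear form of \cite{OSS}. Here $U_e$ has degree $-2$ for $e\in M$ and degree $0$ otherwise. Setting $U_e=0$ on $M$ and $U_e=1$ elsewhere gives homology with top degree $0$. Setting all variables to $1$ gives homology of dimension $2^{n-1}$. For disjoint cycles, viewed as alternating sums of markings, $\mathcal J$ is the linking number up to sign.
\item Differentiating $\partial^2=W$ shows that $\partial W/\partial U_e$ is null-homotopic. Applied to an extra marking of weight $1$ in an arbitrary cell, this shows that all the $\rho_v$ are homotopic.
\end{enumerate}

\subsection{Blocks}
Suppose that the four cells around a lattice point $o$ have weights $\alpha$ (NW), $\beta$ (NE), $\gamma$ (SW) and $\delta$ (SE). We call them a \emph{block}. Let $a,b,c,d$ be the products of the other weights in the upper row, lower row, left column and right column. Write $C=I\oplus I'$, where $I$ is spanned by the states containing $o$. Then
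\[
\partial=\partial_0+\alpha\sA+\beta\sB+\gamma\sC+\delta\sD+\alpha\beta\sR_1+\gamma\delta\sR_2+\alpha\gamma\sK_1+\beta\delta\sK_2+\alpha\beta\gamma\delta\sZ .
\]
Here $\sB,\sC:I\to I'$ and $\sA,\sD:I'\to I$, while $\sR_i,\sK_i,\sZ$ act on $I'$. Erase the two circles through $o$ and give the merged cell weight $e$. The complex of the smaller grid is $C_H=(I,\partial_H)$, where $\partial_H=\partial_0+e\Omega$ and $\Omega$ counts the rectangles containing the merged cell. Let $\pr:C\to I$ be the projection. For $u:C\to I$ write $[u]=\partial_Hu+u\partial$, so that $[\pr]=e\Omega+\alpha\sA+\delta\sD$.

\begin{LE}\label{block}
There are maps $\pi_0,\pi_1:C\to I$, polynomial in $e$ and zero on $I$, with $\pi_0\equiv\sD\pmod e$ and
\begin{align*}
[\pi_1]&=\beta\Omega+b\sA+c\sD&&\text{if }\alpha\beta=eb,\ \beta\delta=ec,\\
[\pi_0]&=(\beta d+\gamma b)\pr+(ed+\alpha\gamma)\pi_1&&\text{if }\alpha\beta=eb .
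\end{align*}
\end{LE}
\begin{proof}
Compare coefficients of monomials in $\alpha,\beta,\gamma,\delta$ in $\partial^2=W$. We find that $\sA,\sB,\sC,\sD$ commute with $\partial_0$, that each $\sK_i$ has square zero and commutes with $\sR_1,\sR_2,\sZ$, and that
\begin{gather*}
\sD\sC=b,\quad\sA\sC=c,\quad\sD\sB=d,\quad[\partial_0,\sR_1]=a+\sB\sA,\quad[\partial_0,\sR_2]=b+\sC\sD,\\
\sA\sR_2=\sD\sK_1,\quad\sD\sR_1=\sA\sK_2,\quad\sR_1\sC=\sK_1\sB,\\
\sA\sR_1=\sD\sR_2=\sD\sK_2=\sD\sZ=0,\qquad\sK_2\sB=\sR_2\sC=0 .
\end{gather*}
Let $u_j=\sD\sK_1\sK_2\sK_1\cdots$ and $v_j=\sA\sK_2\sK_1\sK_2\cdots$, with $j$ factors $\sK_i$. They vanish for large $j$, because each $\sK_i$ raises the Maslov grading defined by a permutation containing the NW and SE cells. The relations give
\[
u_j\sR_1=v_{j+1},\quad v_j\sR_2=u_{j+1},\quad u_j\sR_2=v_j\sR_1=u_j\sZ=0 .
\]
Also $u_j\sC=0$ for $j\ge1$, and $u_j\sB=0$ for even $j\ge2$.

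For odd $j$, we claim that $u_j\sB=\sA\sR_2\sR_1\cdots\sR_2\sB$ is $\Omega$ if $j=1$ and zero otherwise. Label horizontal positions by $s\in(0,n)$, starting at $o$. After $\sB$, the state has a point on the vertical circle through $o$, which no $\sR_i$ moves or encloses. Call a point \emph{upper} if its height lies between $o$ and this point, going upwards, and \emph{lower} otherwise. Let $s_0$ be the position of the point on the horizontal circle after $\sB$, and $s_i$ its position after $i$ further rectangles.

An $\sR_2$-rectangle exchanges this point with a lower point at a larger position. An $\sR_1$-rectangle exchanges it with an upper point at a smaller position. The $i$-th rectangle covers the positions outside the interval between $s_{i-1}$ and $s_i$, and leaves a point at position $s_{i-1}$ on its far edge. Emptiness of $\sB$ excludes upper points in $(0,s_0)$, and emptiness of the final $\sA$ excludes them in $(s_j,n)$. For $j=1$ the three rectangles are thus exactly the pieces of a rectangle counted by $\Omega$.

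For $j\ge3$, each $s_i$ with $i\ge2$ lies strictly between $s_{i-2}$ and $s_{i-1}$. For $i=2$ this is the emptiness of $\sB$. If it holds for $i$, then rectangle $i+1$ covers position $s_{i-2}$, so it is shallower than rectangle $i-1$. Emptiness of the latter then gives the statement for $i+1$. Hence the upper point left at $s_1$ is never moved and lies in $(s_j,n)$. This proves the claim.

It follows that $v_i\sC=u_{i-1}\sK_1\sB$ is $\Omega$ for $i=1$ and zero for $i\ge2$. Write $u_j$ as a word in the $\sR_i$ and apply the Leibniz rule. For $j\ge1$, with $u_{-1}=0$, we get
\[
[\partial_0,u_j]=b\,v_{j-1}+\Omega u_{j-2}+\begin{cases}c\,u_{j-1}&j\text{ odd},\\ d\,u_{j-1}&j\text{ even}.\end{cases}
\]
The two formulas now follow by substitution, with $\pi_0=\sum_ke^ku_{2k}$ and $\pi_1=\sum_ke^ku_{2k+1}$.
\end{proof}

We will use Nakayama's lemma in the following form. A homogeneous map of free matrix factorizations, bounded below, over a positively graded polynomial ring is a homotopy equivalence if it becomes a quasi-isomorphism when the variables are set to zero.

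\begin{LE}\label{stab}
Split a cell of weight $e$ into a block $(\alpha,\beta,\gamma,\delta)=(e,1,V,e)$, with no other markings in the lower row or the left column. The new complex is homotopy equivalent to the cone of $V+d$ on $C_H[V]$.
\end{LE}
\begin{proof}
Here $b=c=1$. For $\pi=\pr+e\pi_1$, Lemma \ref{block} gives $[\pi]=0$ and $[\pi_0]=(V+d)\pi$. So $(\pi,\pi_0)$ is a map to the cone. The case of a $1\times1$ grid is immediate. Otherwise it suffices to treat independent weights in all cells of the old grid, which makes the ring positively graded. With all variables zero, the map is $(\pr,\sD)$. It is a quasi-isomorphism because $\sD\sC=1$ and $\sC\sD\simeq1$.
\end{proof}

Now assume $a+b+c+d=0$. Put $y=a+c$ and $z=a+d$, so that $ab+cd=yz$. Let $R$ be the coefficient ring for $e$ and all weights outside the block. Call a matrix over $R[\alpha,\beta,\gamma,\delta]$ \emph{balanced} if the degree in $\beta,\gamma$ minus the degree in $\alpha,\delta$ is $1$ on entries $I\to I'$, $-1$ on entries $I'\to I$, and $0$ on the others.

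For a balanced matrix $u$, let $u'$ and $u''$ be its values at $(t,1,1,t+ez)$ and $(1,\beta,\gamma,1)$. They act on the free $R$-modules $C'=(I\oplus I')[t]$ and $C''=(I\oplus I')[\beta,\gamma]$. Let $f:C''\to C'$ set $\beta=\gamma=t$ and then multiply $I$ by $t$. Then $u'f+fu''=z\dot u$, where we divide formally, treating the $z$ in $t+ez$ as an indeterminate. We have $(uv)^{\boldsymbol\cdot}=u'\dot v+\dot uv''$.

Let $\partial$ be any odd balanced matrix with $\partial^2=W_0+a\alpha\beta+b\gamma\delta+c\alpha\gamma+d\beta\delta$, where $W_0\in R$. Define $\Psi(C)=C'\oplus C''\oplus C''\theta$, with differential $\partial'$ on $C'$ and
\[
m\mapsto\partial''m+\dot\partial m+(\beta+\gamma+ey)m\theta,\qquad m\theta\mapsto(\partial''m)\theta+zm+fm .
\]
Since $(\partial^2)^{\boldsymbol\cdot}=eyf$, its square is $W_0+eyz$. With $\Psi'(C)=C'$ we get an exact sequence
\begin{equation}\label{ses}
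0\to\Psi'(C)\to\Psi(C)\to\Psi''(C)\to0 .
\end{equation}
These constructions replace each matrix entry by an operator on a fixed module, compatibly with products. So they are functors preserving balanced homotopies, and the functors for different blocks commute.

\begin{LE}\label{psi}
For the complex of a grid with a block, $\Psi(C)\simeq C_H$, provided that $R$ is a positively graded polynomial ring, $z\neq0$, and $a,b,c,d,e$ have one third of the degree of $W$.
\end{LE}
\begin{proof}
By Lemma \ref{block}, $\pi=(\pr+e\pi_1)|_{t=eb}$ is a chain map $C'\to C_H$. On $C''$ with $\beta=eb$, the same lemma gives $[\pi_0]=(\gamma+ed)(b\pr+\pi_1)$. Let $H$ be the divided difference of $\pi_0|_{\beta=eb}$ in the variable $\gamma$, between $eb$ and $ed$. Then $[H]=(b\pr+\pi_1)|_{\beta=\gamma=eb}$, so $[eH]=\pi f$.

Define $\Psi(C)\to C_H$ to be $\pi$ on $C'$, zero on $C''$, and $eH$ on $C''\theta$. Its commutator with the differentials is a chain map which vanishes on $C'$ and $C''\theta$. It therefore vanishes on $zC''$, and so everywhere. When the variables of $R$ are zero, $\Psi(C)$ is quasi-isomorphic to the cone of the injection $f:C''/(\beta+\gamma)\to C'$. The map $\pi$ identifies its cokernel with $I$. Nakayama's lemma finishes the proof.
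\end{proof}

\subsection{The module $\NN$ and exact triangles}
Present a spatial web $\Gamma$ by a grid whose graph $G$ is a subdivision of $\Gamma$. Along each edge the segments point alternately \emph{forward} and \emph{backward}. Choose one backward segment in each component, called its \emph{mark}. Give all forward segments of an edge $e$ the weight $X_e$, and each backward segment its own weight $V_s$. Let $S$ be the quotient of $\F[E_1,E_2,X_e,V_s]$ by
\[
X_a+X_b+X_c=E_1\ \text{ at each vertex},\qquad V_s=q(X_e)\ \text{ at each mark}.
\]
If $\Gamma$ has $2k$ vertices and $\kappa$ components, then $E_1$ and the $X_e$ span a space of dimension $1+b_1(\Gamma)=1+k+\kappa$. So $S$ is a polynomial ring in $n+2$ variables.

We have $W=0$ in $S$. Indeed, the bivalent terms cancel in pairs. Over $\mathbb Z$, the vertex relations define a torsion-free ring in which $6X_aX_bX_c=E_1^3-3E_1\sum X^2+2\sum X^3$, and the sums of this expression over sources and over sinks agree.

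\begin{DEF}
Let $C(\Gamma)=C\otimes S$, and let $\NN(\Gamma)$ be its homology.
\end{DEF}

It is relatively graded, with $X_e$, $\partial$, $V_s$ of degrees $2$, $3$, $4$. \emph{Parity} will mean this degree modulo $2$. By (G3), each $V_s$ on an edge $e$ is homotopic to the product of the other two variables at either end of $e$. So the elements $V_s+q(X_e)$ and $X_aX_b+X_bX_c+X_cX_a+E_2$ of one component are all homotopic, even before the marks are imposed. Thus the choice of marks is immaterial, and \eqref{rel} holds with $E_3=X_eq(X_e)$. In particular $\NN(\Gamma)$ is a finitely generated $\Lambda$-module.

By (G1) and Lemma \ref{stab}, $\NN(\Gamma)$ is an isotopy invariant. The same holds for $C(\Gamma)$ as a differential $\Lambda$-module up to quasi-isomorphism, once an edge is fixed to define $E_3$. Lemma \ref{stab} with $e=1$, and two markings in the SW cell, shows that adding a split unknot tensors $\NN(\Gamma)$ with $\Lambda[X]/p(X)$.

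Choose disjoint edges of $\Gamma$, and two consecutive unzips of each. There is a grid in which each chosen edge is a single marking, with its row extending left and right and its column extending up and down. Split this marking into a block. Keeping only $\alpha,\delta$, or only $\beta,\gamma$, gives two unzips. The band between the two vertical segments turns by $+90^\circ$ in one case and $-90^\circ$ in the other, so these unzips are consecutive. We can make them the chosen ones by arranging these local pictures first and making the rest of the web rectilinear afterwards. Fix the convention for the heights of rows and columns so that $\alpha,\delta$ give $\Gamma^{(j)}$ and $\beta,\gamma$ give $\Gamma^{(j+1)}$.

\begin{PR}\label{cube}
Apply one of $\Psi',\Psi,\Psi''$ at each block, over the ring $S$ of $\Gamma$. The result is quasi-isomorphic to the complex of the web in which each chosen edge is, respectively, replaced by its first unzip, kept, or replaced by its second unzip. In particular \eqref{tri} holds for $T=\NN$, for all edges and all $j$.
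\end{PR}
\begin{proof}
Remove the blocks carrying $\Psi$ by Lemma \ref{psi}, applied before specializing the variables. These equivalences are balanced for the other blocks. The functor $\Psi''$ leaves $\beta,\gamma$ free and tensors with the rank two factorization $(z,\beta+\gamma+ey)$. Up to equivalence, $\Psi'$ leaves $\alpha,\delta$ free and tensors with $(y,\alpha+\delta+ez)$.

Treat these factors in turn. If the first entry is a nonzero linear form, divide the ring by it; this identifies the variables along the unzipped strands. By the dimension count above, the first entry is zero exactly when that unzip increases the number of components. At the end, each remaining factor is the cone of $(V+q(X))+(V'+q(X'))$ for the two new backward segments. These factors join the components of the new web into trees, with one marked component in each tree. So they impose one mark on each unmarked component. The triangle follows from \eqref{ses}.
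\end{proof}

The proof of Lemma \ref{local} now applies to $T=\NN$ and \emph{every} spatial web.

\subsection{The spectral sequence}
\begin{LE}\label{free}
If $\Gamma$ is planar, then $\NN(\Gamma)$ is free over $\Lambda$.
\end{LE}
\begin{proof}
By Lemma \ref{local}, $\NN(\Gamma)$ has rank $\Tait(\Gamma)$ and has no torsion at primes of height one. We induct on the number of vertices; unlinks follow from the circle formula. It suffices to find free modules $P,P'$ with $\operatorname{rk}P-\operatorname{rk}P'=\Tait(\Gamma)$ such that $C(\Gamma)$ is quasi-isomorphic both to a cone $P'\to P$ and to a cone $P\to P'$. Indeed, the first map is then injective, so $\NN(\Gamma)$ has projective dimension at most one and is torsion-free. The cokernel of the second map is a torsion submodule of $\NN(\Gamma)$. So the second map is onto, and its kernel $\NN(\Gamma)$ is free.

If $\Gamma$ has a digon, let $\Gamma'$ be the web without it, and unzip one of its edges. Then $\Gamma^{(\pm1)}=\Gamma'$ and $\Gamma^{(0)}=\Gamma'\sqcup O$. Take $P=\NN(\Gamma^{(0)})$ and $P'=\NN(\Gamma')$.

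Otherwise there is a square. Here and later we call its vertices $v_i$, its edges $f_i=v_iv_{i+1}$, and the third edge at $v_i$ the \emph{leg} $e_i$. Put
\[
\Gamma_1=\Gamma-\{f_2,f_4\},\qquad\Gamma_2=\Gamma-\{f_1,f_3\}.
\]
Unzip $f_4$. Then $\Gamma^{(0)}$ is $\Gamma_2$ with an extra digon. In $\Gamma^{(\pm1)}$, the unzip of $f_2$ with index $0$ is $\Gamma_2$, and the one with index $\mp1$ is $\Gamma_1$, by a Reidemeister II move. So we have triangles
\[
C(\Gamma_1)\to C(\Gamma^{(1)})\to C(\Gamma_2),\qquad C(\Gamma_2)\to C(\Gamma^{(-1)})\to C(\Gamma_1).
\]
No coloring of the four legs extends to all of $\Gamma_1$, $\Gamma^{(\pm1)}$ and $\Gamma^{(0)}$. Hence the composites between the free modules $\NN(\Gamma_1)$ and $\NN(\Gamma^{(0)})$ through $\NN(\Gamma^{(\pm1)})$ vanish. In the derived category, a complex with free homology is isomorphic to its homology, and maps out of it are determined on homology. Combining these triangles with \eqref{tri} therefore gives the two cones, with $P=\NN(\Gamma_1)\oplus\NN(\Gamma^{(0)})$ and $P'=\NN(\Gamma_2)$. The ranks are right because $\Tait(\Gamma)=\Tait(\Gamma_1)+\Tait(\Gamma_2)$.
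\end{proof}

\begin{PR}\label{planar}
For plane webs there are isomorphisms $F_\Lambda(\Gamma)\cong\NN(\Gamma)$ which commute with the edge operators, zips and unzips. The module $\NN(\Gamma)$ lies in one parity.
\end{PR}
\begin{proof}
Tensor both modules with $\Lambda'$. For a coloring $c$, the common kernel of the operators $X_e+\xi_{c(e)}$ is reflexive of rank one, hence free. The only unit of $\Lambda'$ is $1$, so there is a unique isomorphism $\vartheta_c$ between the two kernels. Let $\vartheta=\bigoplus\vartheta_c$, defined over the fraction field. At each prime $\mathfrak p$ of height one, Lemma \ref{local} gives an isomorphism $\vartheta^{\mathfrak p}$ of the localized modules, and shows that their summands are cyclic. On each coloring, $\vartheta$ and $\vartheta^{\mathfrak p}$ differ by a unit at $\mathfrak p$.

In either theory, a zip or unzip is nonzero exactly on the colorings common to the two webs. Its cokernel is torsion-free at $\mathfrak p$. For $F_\Lambda$ this is Lemma \ref{edge}. For $\NN$ it follows from Lemma \ref{local}, since the third web in the triangle has one crossing and so its $2$-factors are unlinks. Thus at $\mathfrak p$ the image is the whole submodule supported on the common colorings. Two surjections between the same cyclic modules differ by a unit. So on each coloring the maps of the two theories, compared by $\vartheta$, differ by a rational function which is a unit at every $\mathfrak p$. This function is $1$.

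We show by induction that $\vartheta$ is an isomorphism over $\Lambda'$. Circles are removed by the circle formula. Otherwise $F_\Lambda(\Gamma)$ is spanned by zips from smaller webs, so $\vartheta$ maps it into $\NN(\Gamma)\otimes\Lambda'$. Its determinant is a unit at every $\mathfrak p$, so it is an isomorphism. By uniqueness it commutes with permutations of the $\xi_i$, and so descends to $\Lambda$.

The same induction gives the parity statement, because all zips along the edges of a face are nonzero on the canonical coloring.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ss}]
Replace every crossing of a diagram by its singular resolution, and apply Proposition \ref{cube} to the new edges. A positive crossing corresponds to $\Psi''\simeq\cone(\Psi'\to\Psi)$, and a negative one to $\Psi'\simeq\cone(\Psi\to\Psi'')$. So $C(\Gamma)$ is quasi-isomorphic to the total complex of a commutative cube. Filter it by the sum of the coordinates. By Proposition \ref{planar}, the first page with its differential is $F_\Lambda(D)$. Now tensor with $\Lambda'$.
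\end{proof}

\begin{COR}\label{Nfree}
If $\dim\HH(\Gamma;\F)=\Tait(\Gamma)$, then $\NN(\Gamma)$ is free over $\Lambda$.
\end{COR}
\begin{proof}
The second page is free by Proposition \ref{degree}. Each coloring occurs in just one degree, so all later differentials vanish.
\end{proof}

\section{The module $\NN$ and short faces}\label{short}
Call $\Gamma$ \emph{admissible} if it is abstractly planar, its disjoint cycles have linking number zero, and $\NN(\Gamma)$ is free over $\Lambda$. In this section $\Gamma$ is admissible, and faces are those of a plane embedding $\Gamma_0$ whose components lie in disjoint disks.

\subsection{Comparison with the planar embedding}
Choose grids for $\Gamma$ and $\Gamma_0$ with the same abstract graph $G$, and let $C,C_0$ be their complexes. Call a subgraph $G'\subset G$ \emph{trivial} if it contains all vertices, its components are single segments and cycles, and these cycles form an unlink in $\Gamma$.

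\begin{LE}\label{compare}
For each trivial $G'$, there is a $\mathcal G$-homogeneous homotopy equivalence $\phi_{G'}:C\to C_0$ over $\mathcal A[U_e^{-1}:e\notin G']$ which preserves $\gr_M$ for all perfect matchings $M\subset G'$. With all variables inverted, there is a homogeneous equivalence $\phi$ which preserves every $\gr_M$.
\end{LE}
\begin{proof}
Isotope the two embeddings to agree on $G'$, and pass from one to the other by replacing the other segments one at a time. Replacing $e$ does not change $G-e$, so (G1) gives an equivalence at $U_e=1$, homogeneous for $\mathcal G/\langle e\rangle$. Each segment lies in a perfect matching, so $e$ has infinite order in $\mathcal G$. The equivalence therefore lifts to a homogeneous one with $U_e$ inverted. Let $\phi_{G'}$ be the composite. Specializing as in (G2) shows that it preserves $\gr_M$ for $M\subset G'$.

Fix a perfect matching $M_0$, and let $\sigma(M)$ be the shift of $\gr_M$ under $\phi_{M_0}$. It is even, since the relative sign of two matchings depends only on $G$. By (G2) it is an affine function of $M$ plus the difference of the quadratic forms $\mathcal J(M,M)$ of the two grids. Suppose that $M$ and $M'$ can both be changed along a face $f$, to $M+f$ and $M'+f$. Then $M-M'$ is a sum of cycles disjoint from $f$, so $\mathcal J(f,M-M')=0$ in both grids. Hence $\sigma(M+f)-\sigma(M)$ depends only on $f$.

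In a connected plane bipartite graph whose edges all lie in perfect matchings, any two perfect matchings are related by changes along bounded faces \cite{ZZ}. The bounded faces form a basis of the cycle lattice, which is a direct summand of the edge lattice. So $\sigma(M)=2\sum_{e\in M}a_e$ for some integers $a_e$; a constant term is absorbed using the segments at one vertex. Put $\phi=\prod U_e^{a_e}\cdot\phi_{M_0}$.
\end{proof}

\begin{LE}\label{extend}
Let $S'$ be a positively graded polynomial ring which is a graded $\mathcal A$-algebra. Suppose that $H(C\otimes S')$ and $H(C_0\otimes S')$ are supported on a closed set $\mathcal Z$, and are Cohen--Macaulay of dimension $\dim\mathcal Z$. Assume:
\begin{enumerate}
\item at each point $\eta\in\mathcal Z$ of top dimension, no $U_e$ vanishes, $\F$ is algebraically closed in the residue field $k(\eta)$, and the maximal ideal has height $n-1$ and is generated by elements null-homotopic on both complexes;
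\item at each point of dimension $\dim\mathcal Z-1$, the segments with $U_e=0$ form an empty or a trivial subgraph.
\end{enumerate}
Then $\phi$ induces an isomorphism of the two homologies.
\end{LE}
\begin{proof}
At $\eta$ all the $\rho_v$ have the same value $\rho$. So $e\mapsto U_e$, $\mu\mapsto\sqrt\rho$ defines a character of $\mathcal G$. Rescale the generators by this character. A homogeneous matrix evaluated at $\eta$ becomes a scalar multiple of its value at $U_e=1$, and in even degree the scalar is a Laurent monomial determined by the degree. By (G2), $H(C\otimes k(\eta))$ therefore has dimension $2^{n-1}$. Tensoring with the Koszul complex on $n-1$ null-homotopic parameters multiplies the homology by $2^{n-1}$. Hence $H(C\otimes S')_\eta\cong k(\eta)$, and likewise for $C_0$.

The map $\phi_{G'}^{-1}\phi$ acts on this line by a scalar, which is also an eigenvalue on $H(C\otimes k(\eta))$. So it is a monomial $U^a$, independent of $\eta$, times a nonzero element algebraic over $\F$. By (1) this element is $1$.

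We have $\sum_{e\in M}a_e=0$ for every $M\subset G'$. Since $G'$ consists of disjoint even cycles and single segments, $U^a$ is a product of ratios $\rho_v/\rho_{v'}$ and of powers of variables outside $G'$. The ratios act as $1$ on homology. Thus $\phi$ is an isomorphism at every point described in (2). A Cohen--Macaulay module is the intersection of its localizations in codimension at most one, so the lemma follows.
\end{proof}

\begin{PR}\label{same}
There is a homogeneous isomorphism $\NN(\Gamma)\cong\NN(\Gamma_0)$ respecting the edge operators. Every $2$-factor of $\Gamma$ is an unlink.
\end{PR}
\begin{proof}
Apply Lemma \ref{extend} to $S$, with $\mathcal Z$ defined by \eqref{rel} and $V_s=q(X_e)$. These equations are generically reduced, and their generic residue fields lie in $\F(\xi_1,\xi_2,\xi_3)$. At a point of dimension two, at most one root of $p$ is zero. So the vanishing segments form a perfect matching or the empty set. This proves the first claim.

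Let $Z$ be a $2$-factor with $m$ components, presented by a grid of size $n'$. Apply Lemma \ref{local} to $\Gamma$ and $\Gamma_0$ at $(\xi_1,\xi_2,\xi_3)=(0,0,1)$. It shows that at the point $X=V=E_2=0$, $E_1=1$, the module $\NN(Z)$ agrees with that of the unlink. So it is the quotient of the local ring by a regular sequence of length $n'-1$, and its total $\operatorname{Tor}$ with $\F$ has dimension $2^{n'-1}$. This bounds the dimension $2^{n'-m}\dim\widehat{HFL}(Z)$ of the fully blocked grid homology. Thus $\dim\widehat{HFL}(Z)\le2^{m-1}$. This is the least possible value, and only the unlink attains it \cite[Proposition 1.4]{Ni}.
\end{proof}

\subsection{Short faces}
A \emph{short face} is a digon, or a square none of whose edges or legs lies in a $2$-edge cut.

\begin{LE}\label{exist}
A connected plane web with vertices has a short face $Q$, and deleting the vertices of $Q$ leaves a connected graph. If $Q$ is a square, let $P_i$ be the face across $f_i$. Then $P_i$ and $P_{i+1}$ share only a leg, and $P_i$ and $P_{i+2}$ are disjoint.
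\end{LE}
\begin{proof}
The net flow across any edge cut is divisible by $3$. So there are no bridges, and the edges of a $2$-edge cut point in opposite directions. Suppose there is no digon. If there is a $2$-edge cut, take one with a smallest side, and close up that side by a new edge $g$. The resulting web, or the original one if there was no cut, has no $2$-edge cut and no digon. By Euler's formula it has at least six squares. At most four meet $g$, and any other is a short face.

Each component left after deleting $Q$ is attached by at least two legs, and by at least three if $Q$ is a square. So there is at most one. Two faces sharing two edges give a $2$-edge cut, so the $P_i$ are distinct and adjacent ones share only a leg. Opposite ones have the same color in the $3$-coloring of faces, so they are disjoint.
\end{proof}

Fix a short face $Q$ with $2l$ edges, and choose the marks off $Q$. We define a ring $S_Q$ in the same way as $S$, but drop the relations at the vertices of $Q$. Instead, every second edge of $Q$ has the same variable $u$. The others have free variables $x_1,\dots,x_l$, and the two legs adjacent to the edge $x_i$ have the same variable $\ell_i$. The terms of $W$ on $Q$ cancel. The others sum to zero, as they do for the web with the $u$-edges deleted. So $W=0$ in $S_Q$, which is a polynomial ring in $n+3$ variables. Put $\NN_Q=H(C\otimes S_Q)$.

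By (G3) and Lemma \ref{exist}, the following relations hold up to homotopy. Each $V_s$ is the product of the other two variables at an end of its edge, or $q(X_e)$ on a circle. The relations \eqref{rel} hold off $Q$. Finally,
\begin{equation}\label{Z}
x_iu=q(\ell_i),\qquad x_1\ell_1=x_l\ell_l .
\end{equation}
Let $\mathcal Z$ be the set they define. Where $E_3\ne0$, it is parametrized by the roots of $p$ and by $u$. So there it has dimension four and satisfies condition (1) of Lemma \ref{extend}.

Where $E_3=0$ and $E_2\ne0$, it has dimension at most three, and exactly one variable vanishes at each vertex unless $u$ and all $x_i$ vanish. This exception has dimension at most two. Where $E_3=E_2=0$, we have $x_iu=0$. Dimension three then occurs only if $l=2$, $E_1\neq0$, $u=\ell_1=\ell_2=0$, and $x_1,x_2$ are free. In that case the vanishing segments are a $2$-factor together with isolated segments. By Proposition \ref{same}, condition (2) holds as well.

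\begin{PR}\label{CM}
The module $\NN_Q$ is Cohen--Macaulay of dimension four.
\end{PR}
\begin{proof}
It suffices to find a linear form $x\in S_Q$ such that the homology over $S_Q/(x)$ lies in one parity and has depth at least three. The long exact sequence and Nakayama's lemma then show that $x$ is injective on $\NN_Q$, with that homology as cokernel. For a digon, $S$ is such a quotient, by Propositions \ref{planar} and \ref{same}.

For a square, take $y,z$ as in Lemma \ref{edge} at the edge $x_1$. Over $S[w]$, add $w$ to the weight of the forward segments of this edge. Then $\partial^2=wyz$. The ring $S[w]/(y)$ is the quotient of $S_Q$ by $x_2+u+\ell_2+E_1$. Let $\NN'$ be the homology over this ring, and write $\NN=\NN(\Gamma)$, which we may take to be even.

The homology over $S/(y)$ has even part $\NN/y\NN$ and odd part $\ker y$. The Bockstein for $w$ is induced by $\frac{d}{dw}\partial|_{w=0}$. This operator is a null-homotopy of $yz$ over $S$, so the Bockstein $\NN/y\NN\to\ker y$ is multiplication by $z$. It is injective by Lemma \ref{edge} and Propositions \ref{planar} and \ref{same}. Hence $w$ is surjective on the even part of $\NN'$, which is therefore zero. We get an exact sequence
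\[
0\to\NN/y\NN\to\NN'\xrightarrow{w}\NN'\to\ker y\to0 .
\]
The outer terms are free over $\Lambda$, so they have depth three. It follows that $w$ is injective on the local cohomology $H^i_{\mathfrak m}(\NN')$ at the origin for $i<3$. These groups are $w$-torsion, so they vanish.
\end{proof}

Define a grading, the \emph{weight}, by giving the segments of $Q$ the weights $\pm1$ alternately and all others weight zero, with $x_i$ of weight $1$ and $u$ of weight $-1$. The relations of $S_Q$ are homogeneous for it, unlike those of $S$.

\begin{PR}\label{inherit}
Deleting one edge of a short digon, or two opposite edges of a short square, gives an admissible web.
\end{PR}
\begin{proof}
Only freeness needs proof. Let the deleted edges be the $u$-edges, and choose a grid in which each is a single segment. By (G1) and Lemma \ref{stab}, setting $u=1$ gives the complex of the smaller web $\Gamma'$, with the $x_i$ as backward variables. The weight grading gives $\NN_Q[u^{-1}]\cong\NN(\Gamma')[u^{\pm1}]$. So $\NN(\Gamma')$ is Cohen--Macaulay of pure dimension three. Being finitely generated and graded over $\Lambda$, it is free.
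\end{proof}

Let $|Q|$ be the number of segments in $Q$. The \emph{width} of $\SFH(G)$ is the difference between its largest and smallest weights.

\begin{PR}\label{width}
For a suitable grid presentation $G$ of $\Gamma$, the width of $\SFH(G)$ is at most $|Q|/2-1$.
\end{PR}
\begin{proof}
The web $\Gamma_0$ has a grid in which $Q$ is a doubly marked cell or a block. Its width is then at most $0$ or $1$, respectively. By Lemma \ref{stab}, a stabilization on $Q$ increases the width and $|Q|/2$ by one, and other stabilizations change neither. So the bound holds for $\Gamma_0$ after passing to a common subdivision $G$.

By Proposition \ref{CM} and Lemma \ref{extend}, $\phi$ identifies the modules $\NN_Q$ of $\Gamma$ and $\Gamma_0$. Set all variables of negative weight to zero. The variable $u$ is injective on $\NN_Q$, and the others are homotopic to multiples of $u$. So the resulting homology is $\NN_Q/u\NN_Q$ tensored with a fixed graded vector space.

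The remaining variables have nonnegative weights. The lowest weight part of a minimal model is thus a nonzero minimal complex over the subring of weight zero, and is not acyclic. The generators of the minimal model form $\SFH(G)$. Hence the lowest weights in $\SFH$ for $\Gamma$ and $\Gamma_0$ correspond under $\phi$. Exchanging the roles of the two classes of edges of $Q$, with the same $\phi$, shows that the highest weights correspond too.
\end{proof}

\section{The detection of planar webs}\label{detect}
A \emph{spanning disk} for a cycle of $\Gamma$ is a disk bounded by it whose interior misses $\Gamma$. A \emph{longitude} of the cycle is a curve on the boundary of the exterior which crosses the meridian of each of its edges once and misses the other meridians. Two longitudes differ by twists along these meridians.

\subsection{Punctured disks}
Let $\Gamma$ be admissible, with short face $Q$. The canonical coloring provides a perfect matching $M'$ of the vertices not on $Q$. Call an intersection of an oriented surface with $\Gamma-Q$ \emph{good} if it is positive on an edge outside $M'$, or negative on an edge of $M'$.

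\begin{LE}\label{disks}
For each orientation of $Q$, some longitude of $Q$ bounds a disk $D_\pm\subset S^3-Q$ all of whose intersections with $\Gamma$ are good.
\end{LE}
\begin{proof}
Take $G$ from Proposition \ref{width}, and let $X$ be its sutured exterior. By the connected sum formula \cite[Proposition 9.15]{J1} we may discard the parts of $\Gamma$ split from $Q$. Then $X$ is irreducible, and $\SFH(G)\ne0$ by (G2), so $X$ is taut \cite[Proposition 9.18]{J1}.

The two orientations of $Q$ give classes in $H_2(X,\partial X)\cong H_1(G)$. By \cite[Lemma 0.7]{Ga}, they are represented by groomed surfaces $S_\pm$ giving taut decompositions. We discard closed components. The sutures cut $\partial X$ into pairs of pants and annuli. So grooming means that $\partial S_\pm$ consists of one longitude $\lambda_\pm$ and of curves parallel to sutures $m_e$ off $Q$, oriented as the sutures. Cap these curves by meridian disks to get surfaces $\bar S_\pm$. With a suitable sign convention, they meet all segments positively.

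Fix a trivialization $t$ of the boundary plane field as in \cite{J2}. By Theorems 1.3 and 1.4 and Lemmas 3.9 and 3.10 there, $\SFH(G)$ is nonzero in $\mathrm{Spin}^c$ structures $\mathfrak s_\pm$ with
\[
\langle c_1(\mathfrak s_\pm,t),[S_\pm]\rangle=c_\pm:=\chi(S_\pm)-|Q|/2-r(\partial S_\pm),
\]
where $r$ is the rotation number relative to $t$. So the width is at least $-(c_++c_-)/2$.

For $e\not\subset Q$, let $p_e\ge0$ be the total number of curves of $\partial S_\pm$ parallel to $m_e$. For $e\subset Q$, let $p_e$ be the number of twists along $m_e$ by which $\lambda_+$ differs from the reverse of $\lambda_-$. Then $r(\partial S_+)+r(\partial S_-)=\sum p_er(m_e)$. Since $\sum p_em_e=0$ in $H_1(X)$, there are integers $n_v$ with $p_{vv'}=n_v+n_{v'}$. By Poincar\'e--Hopf, $\sum_{e\ni v}r(m_e)=2-\deg v$.

Let $\tilde M'$ consist of the forward segments of $M'$ and the backward segments of the other edges off $Q$. It is a perfect matching of the vertices of $G$ off $Q$, so $\sum n_v=\sum_{\tilde M'}p_e+\frac12\sum_Qp_e$. Therefore
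\[
-\sum_ep_er(m_e)=\sum_ep_e-2\sum_vn_v=\sum_{e\not\subset Q}p_e-2\sum_{e\in\tilde M'}p_e ,
\]
and hence
\[
c_++c_-=\chi(\bar S_+)+\chi(\bar S_-)-2\sum_{e\in\tilde M'}p_e-|Q| .
\]
A closed component of $\bar S_\pm$ has the same intersection number with every perfect matching of $G$. It meets some segment, so it meets $\tilde M'$, and it contributes at most $0$ to this formula. Each of the two components with boundary contributes at most $1$. By Proposition \ref{width} both contribute exactly $1$. They are therefore disks missing $\tilde M'$, as required.
\end{proof}

\begin{LE}\label{cut}
Either $Q$ has a spanning disk, or $Q$ is a square and the disks $D_\pm$ can be chosen disjoint, each meeting $\Gamma$ once. In the second case, their boundaries separate the legs $e_1,e_3$ from $e_2,e_4$ on the boundary torus of a neighborhood of $Q$.
\end{LE}
\begin{proof}
We start with a count. Let a $2$-cycle have intersection numbers $p_e$ with the edges of $\Gamma$. Suppose that off $Q$ these numbers come from $\nu$ good intersections. Write $p_{vv'}=n_v+n_{v'}$ and $\tau=\sum n_v$. Then $\sum_ep_e=3\tau$ and $\tau=\sum_{M'}p_e+\frac12\sum_Qp_e$. Hence
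\begin{equation}\label{count}
\nu=\sum_ep_e-\sum_Qp_e-2\sum_{M'}p_e=\tau\le\tfrac12\sum_Qp_e .
\end{equation}

Let $T$ be the boundary torus of a neighborhood of $Q$. The curves $\partial D_\pm$ are sections of $T\to Q$ which avoid the legs. Suppose that pieces of $D_+$ and $D_-$ form a cycle together with a region of $T$. Let $J$ be the set of vertices of $Q$ whose legs cross that region. Cancel these crossings by adding small spheres around the vertices in $J$. Then \eqref{count} shows that the two pieces have at most
\begin{equation}\label{J}
|\#\{\text{sources in }J\}-\#\{\text{sinks in }J\}|
\end{equation}
punctures in total. This is at most one unless $J$ consists of two opposite vertices of a square.

Choose $D_\pm$ as in Lemma \ref{disks} with the least number of intersection curves. Suppose that there is a circle of intersection, and take one innermost in $D_+$. It bounds subdisks of $D_+$ and $D_-$. Either they induce the same orientation on it, or they form a cycle and are unpunctured by \eqref{count}. In both cases the first can replace the second, contrary to minimality.

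An outermost arc in $D_+$ joins two points of $\partial D_+\cap\partial D_-$ which are consecutive along $Q$ and have opposite signs. So it is also outermost in $D_-$, and the two subdisks form a cycle with a bigon in $T$. If there are any arcs, there are two such bigons, lying over intervals of $Q$ with disjoint interiors. At most one of these intervals contains two opposite vertices of a square. For the other bigon, \eqref{J} shows that one subdisk is unpunctured. It can replace the other, again contrary to minimality.

So the disks are disjoint. Applying \eqref{J} to an annulus of $T$ between them finishes the proof.
\end{proof}

\begin{PR}\label{span}
If $Q$ is a digon, or a square for which $\Gamma_1$ and $\Gamma_2$ are planar, then $Q$ has a spanning disk.
\end{PR}
\begin{proof}
We need only treat the second case of Lemma \ref{cut}. The disks divide the exterior of $Q$ into two balls. Each of the four paths $P_i-f_i$ passes from one ball to the other, so it contains a puncture. An edge lies on only two faces. By planarity of $\Gamma_0$, we cannot have one puncture on $P_1\cap P_3$ and the other on $P_2\cap P_4$. So the punctures lie on opposite legs, say $e_2$ and $e_4$.

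By Lemma \ref{exist}, one of the balls, $B$, meets the component of $Q$ only in initial arcs of $e_2$ and $e_4$. It may also contain other components of $\Gamma$. Picture $B$ as a round ball, with $Q$ just outside the equator and the two punctures at the poles.

We claim that the four-punctured sphere $\partial B$ compresses in $B-\Gamma$. It does not compress on the outside in the complement of $\Gamma_1$, because a connected subgraph joins all four ends there. Suppose that it is incompressible on both sides. The cycle $P_1$ has a spanning disk in the planar web $\Gamma_1$, and we can remove its circles of intersection with $\partial B$. What remains in $B$ is a disk showing that the arc of $e_2$ is boundary parallel. The frontier of its neighborhood compresses $\partial B$, a contradiction.

So a disk $E\subset B-\Gamma$ separates the two arcs. Neither arc has a local knot, since $P_1$ and $P_3$ are unknotted. They form a rational tangle. Give the slopes $0$ and $\infty$ to the curves around the arcs of the great circle through the four ends, and let $\partial E$ have slope $i/j$.

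The link $P_1\cup P_3\subset\Gamma_1$ is an unlink. Replacing $f_1,f_3$ by $f_2,f_4$ gives a cycle of $\Gamma_2$, hence an unknot. This replacement rotates $B$ by $\pi$ about the polar axis, which changes the slope $i/j$ to $-j/i$. The double branched covers $S^1\times S^2$ and $S^3$ are thus Dehn fillings of one manifold, at distance $i^2+j^2$. The first slope is the rational longitude, so the distance divides $|H_1(S^3)|=1$.

Hence $\partial E$ has slope $0$ or $\infty$. It is isotopic to the equator, pushed above one of the two equatorial ends and below the other. This is a longitude of $Q$, so $E$ extends to a spanning disk.
\end{proof}

\subsection{Squares with a spanning disk}\label{band}
\begin{LE}\label{fill}
Let $Y$ be a compact orientable $3$-manifold with a torus boundary component $T$. Let $\lambda\subset\partial Y-T$ be a simple closed curve, null-homologous in $Y$. If $\lambda$ bounds a disk in two different Dehn fillings along $T$, then it bounds a disk in $Y$.
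\end{LE}
\begin{proof}
Suppose not. Compress $\partial Y-T-\lambda$ as far as possible, split along essential spheres, cap off boundary spheres, and keep the piece containing $\lambda$. By innermost disk arguments the hypotheses persist, and this piece contains $T$. So we may assume that $Y$ is irreducible and that $\Sigma=\partial Y-T-N(\lambda)$ is incompressible.

For each component of $\partial Y-T$, take an irreducible manifold with incompressible boundary of the same genus. Glue these to $Y$ along $\Sigma$ only. The result $Y'$ is irreducible, and its boundary consists of $T$ and a torus containing $\lambda$. The curve $\lambda$ is not null-homotopic in $Y'$. Take a norm-minimizing surface with boundary $\lambda$, disjoint from $T$. Its component with boundary is not a disk, so it fails to minimize the Thurston norm in both fillings. But in a Haken manifold bounded by tori, a norm-minimizing surface disjoint from a boundary torus stays norm-minimizing in all fillings of that torus except at most one \cite[Corollary 2.4]{Ga}.
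\end{proof}

\begin{LE}\label{face}
Let $\Gamma'$ be a planar web, $P$ a face cycle of some plane embedding of its graph, and $\lambda$ a longitude of $P$ which is null-homologous in the exterior. Then $\lambda$ bounds a spanning disk. For any such disk $\Delta$, the set $\Gamma'\cup\Delta$ lies in a union of disjoint embedded spheres.
\end{LE}
\begin{proof}
All planar embeddings of a graph are isotopic \cite{Ma}. So we may put the components on disjoint spheres, with $P$ as a face. Let $\lambda$ differ from the boundary of this face by $\tau_e$ twists on each edge $e$ of $P$. The meridian of $e$ is determined in homology by the face across $e$, and different faces give independent classes. So the $\tau_e$ sum to zero over the edges shared with any one face. Two such edges are cut by a sphere meeting $\Gamma'$ in no other point, and a full twist along it changes their $\tau_e$ by $1$ and $-1$. We may therefore assume that $\lambda$ is the boundary of the face.

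Now replace that face by $\Delta$. Remove the circles in which the other faces meet $\Delta$, by surgery along innermost disks of $\Delta$. The resulting disks form the required spheres.
\end{proof}

\begin{PR}\label{bandPR}
Let $Q$ be a short square of an admissible web $\Gamma$. If $Q$ has a spanning disk and $\Gamma_1,\Gamma_2$ are planar, then $\Gamma$ is planar.
\end{PR}
\begin{proof}
Let $\Delta_Q$ be the spanning disk. Any longitude of $P_2$ has linking number zero with all cycles disjoint from $P_2$. So its homology class is a combination of meridians of edges of $P_2$, and $P_2$ has a null-homologous longitude $\lambda_2$. Its algebraic intersection with $\partial\Delta_Q$ is zero. Since $P_2$ and $Q$ share only one edge, the two curves can be made disjoint. Choose $\lambda_4$ in the same way.

In $\Gamma_1$, the faces $P_2,Q,P_4$ merge into one face $P$. The curves $\lambda_2,\partial\Delta_Q,\lambda_4$ combine into a null-homologous longitude $\lambda$ of $P$. Let $D_K$ be a small disk which cuts $\Delta_Q$ in an arc from $f_1$ to $f_3$, and let $K$ be its boundary. Let $Y$ be the exterior of $\Gamma_1\cup K$. Since $\lambda$ has linking number zero with $K$, it is null-homologous in $Y$.

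By Lemma \ref{face}, $\lambda$ bounds a disk in the meridional filling of $K$. In the $0$-filling, the twice punctured disk $D_K$ closes up to an annulus. Cutting along it gives the exterior of $\Gamma_2$, and its two copies are meridional annuli on $f_2$ and $f_4$. There $\lambda_2$ and $\lambda_4$ bound disks by Lemma \ref{face}, which can be made disjoint. These glue along the arc $D_K\cap\Delta_Q$ to a disk bounded by $\lambda$. By Lemma \ref{fill}, $\lambda$ bounds a disk $\Delta$ in $Y$.

The pair of pants $D_K\cap Y$ is incompressible. Its meridional boundary curves are nonzero in homology, and a compression parallel to $K$ would make $\{f_1,f_3\}$ an edge cut of $\Gamma_1$, contrary to Lemma \ref{exist}. So we may assume that $\Delta\cap D_K$ is a single arc joining the two punctures. Such an arc is unique up to isotopy. Since $\Delta_Q$ can be shrunk to a thin band along it, we may arrange that $\Delta_Q\subset\Delta$. Then $\Gamma\subset\Gamma_1\cup\Delta$, which lies on disjoint spheres by Lemma \ref{face}. So $\Gamma$ is planar.
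\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{theta}]
The implications (a)$\Rightarrow$(b)$\Rightarrow$(c) follow from \cite{Ma} and the invariance of $\HH$ \cite{X}. Proposition \ref{degree} gives (c)$\Rightarrow$(d). By Corollary \ref{Nfree}, (d) implies that $\Gamma$ is admissible.

We show that admissible webs are planar, by induction on the number of vertices. If there are none, then $\Gamma$ is a $2$-factor of itself, hence an unlink by Proposition \ref{same}. Otherwise choose a short face $Q$. The smaller webs in Proposition \ref{inherit} are admissible, hence planar. By Proposition \ref{span}, $Q$ has a spanning disk. If $Q$ is a digon, then $\Gamma$ is obtained from a planar web by inserting a small digon in an edge, so it is planar. If $Q$ is a square, Proposition \ref{bandPR} applies. This proves (d)$\Rightarrow$(a).

A theta graph has six Tait colorings and no disjoint cycles. So the corollary follows from Proposition \ref{degree} and the equivalence of (a) and (d).
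\end{proof}

\end{document}
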